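\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}

\title{Robust permanence of polynomial and power law\\ dynamical systems in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brunner and Craciun introduced tropically endotactic systems as a criterion for the permanence of two-dimensional polynomial dynamical systems with time-dependent coefficients. We prove a criterion of this type in every dimension. It implies the Extended Permanence Conjecture for endotactic systems, with ultimate bounds that are polynomial in the range of the coefficients, and it also covers systems that are not endotactic. We prove two converses: the endotactic condition is exactly the condition for robust permanence in all orthogonal coordinate systems, and in the plane a strict tropical condition is equivalent to stable permanence. A counterexample shows that a boundary case has to be removed from the original two-dimensional theorem.
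\end{abstract}

\section{Introduction}

Models of reaction networks and interacting populations are often polynomial differential equations whose coefficients are poorly known and may change with time. One would like to decide from the structure of such a model that no species dies out (\emph{persistence}), and that all solutions compatible with the same conservation laws end up in one compact subset of $\R^d_{>0}$ (\emph{permanence}).

The systems in question have the form
\begin{equation}\label{vk}
\dot x=\sum_{k\in\cE}\ka_k(t)\,x^{s_k}v_k,\qquad x\in\R^d_{>0},\qquad \eps\le\ka_k(t)\le 1/\eps ,
\end{equation}
where $s_k,v_k\in\R^d$, $x^s=\prod_i x_i^{s_i}$, and the $\ka_k$ are measurable. As in \cite{BC}, we call \eqref{vk} a \emph{v$\ka$-polynomial dynamical system}, generated by the graph with edges $s_k\to s_k+v_k$.

Craciun, Nazarov and Pantea \cite{CNP} proved that endotactic v$\ka$-polynomial systems in the plane are permanent. Their \emph{Extended Permanence Conjecture} asserts this in every dimension (see also \cite{CD}). It is known for strongly endotactic graphs \cite{GMS}, and in particular for weakly reversible graphs with one linkage class (see also \cite{BH}). Brunner and Craciun \cite{BC} enlarged the planar class to the tropically endotactic systems. In 2026, Craciun \cite{Cr} showed that bounded solutions of toric differential inclusions are persistent; by \cite{CD} this applies to bounded solutions of endotactic systems. Two preprints of OpenAI \cite{OA1,OA2} then proved boundedness, persistence and permanence for weakly reversible mass action systems with constant coefficients. Persistence of bounded solutions for another class of networks is obtained in \cite{Pa} and \cite{Fe}.

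\bigskip
We treat variable coefficients, real exponents and graphs that need not be endotactic, in any dimension and without assuming that solutions are bounded. The idea of \cite{BC} is to separate, in each logarithmic direction $p$, the possible velocities from the directions of escape. In higher dimensions the normals $\phi(p)$ of the separating hyperplanes must also be compatible with one another. We call a compatible choice a \emph{tropical gradient} (Definition~\ref{def:grad}), and a system that admits these normals \emph{$\phi$-endotactic} (Definitions~\ref{def:incl} and~\ref{def:graph}). In the plane, compatibility can always be arranged. The choice $\phi(p)=p$ gives the endotactic graphs.

\begin{theorem}\label{intro1}
In any dimension, a $\phi$-endotactic differential inclusion is persistent and has bounded trajectories. A strictly $\phi$-endotactic differential inclusion is permanent.
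\end{theorem}

\begin{theorem}\label{intro2}
In any dimension, a v$\ka$-polynomial dynamical system generated by a $\phi$-endotactic graph is permanent. For $\eps\le1/2$, every solution eventually satisfies $\eps^{C}\le x_i(t)\le\eps^{-C}$, where $C$ depends only on the graph and the compatibility class. In particular, the Extended Permanence Conjecture is true.
\end{theorem}

We also obtain converses. No condition weaker than being endotactic can guarantee persistence independently of coordinates (Theorem~\ref{thm:rot}). Strict separation in each direction is necessary for a stable form of permanence in every dimension; it is sufficient for $d=2$, but not for $d\ge3$ (Theorem~\ref{thm:local}).

For $d=2$, Theorem~\ref{intro1} recovers the results of \cite{BC} for inclusions and uniformly strict embeddings, apart from a boundary case in which a separating line is forced to be parallel to a coordinate axis (Remark~\ref{rmk:BC}). That case cannot be included: Section~\ref{sec:spiral} gives a counterexample to Theorems 1.1 and 1.2 of \cite{BC}, as stated in the 2017 arXiv version.

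Our method owes a great deal to \cite{OA1,OA2}. The approximation by affine functions with an arbitrary tolerance, the use of a plateau as an invariant region, and the passage from one scale to the next all come from there. For $\phi(p)=p$, Lemma~\ref{lem:main} below is a form of \cite[Lemma 2.1 and Corollary 2.2]{OA1}, and the endotactic case of Theorem~\ref{intro2} could also be derived from that result and the estimate \eqref{flux}. Those papers use one minimum of affine functions and obtain convex regions. For general $\phi$ we give a different construction, which does not need convexity. No result of these preprints is assumed.

\section{Differential inclusions}

We write $|\cdot|$ for the maximum norm, $Q=[-1,1]^d$, $\be_i$ for the standard basis, $\one_J=\sum_{j\in J}\be_j$, and $\one=(1,\dots,1)$. The vector $p\vee t$ has coordinates $\max(p_i,t)$. Exponentials and logarithms of vectors are taken coordinatewise. Points of $\R^d_{>0}$ will be written $x=e^{Lp}$, where $L>0$ is a large scale.

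\subsection{Persistence and permanence}

A \emph{solution} of $\dot x\in F(x)$ is a locally absolutely continuous curve $[0,t_1)\to\R^d_{>0}$, $t_1\le\infty$, that satisfies the inclusion almost everywhere. Fix a linear subspace $S$ containing all the sets $F(x)$. Each solution stays in a \emph{compatibility class} $P=(x_0+S)\cap\R^d_{>0}$.

\begin{definition}
A system is \emph{persistent} if the coordinates of each solution have a positive lower bound. It is \emph{permanent} if each solution stays in a compact subset of $\R^d_{>0}$, and each class $P$ has a compact subset that eventually contains every solution $[0,\infty)\to P$.
\end{definition}

\subsection{Escape directions}

For $p\ne0$, let $m=m(p)$ be the largest of the nonzero coordinates of $p$, and call $i$ a \emph{leading index} if $p_i=m$. Note that $p_i>m$ is possible only if $p_i=0>m$. The cones of \emph{escape directions} and \emph{outward normals} are
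\begin{align*}
B(p)&=\{w:\ mw_i\ge0\text{ if }p_i=m,\quad w_i=0\text{ if }p_i<m\},\\
\Sigma(p)&=\{n:\ mn_i>0\text{ if }p_i=m,\quad n_i=0\text{ if }p_i>m\}.
\end{align*}
The closure of $\Sigma(p)$ is the dual cone of $B(p)$. In the plane, $B(p)$ is the limit as $\delta\to0$ of the cone $B^\delta$ that \cite[Section 2.3]{BC} displays for the ray through $p$.

\begin{lemma}\label{lem:out}
Let $r\ne0$ and $n\in\Sigma(r)$. There is $\eta>0$ such that, for large $L$ and uniformly for $|p-r|<\eta$:
\begin{enumerate}
\item[(a)] $\sum_i n_ip_ie^{Lp_i}>0$;
\item[(b)] $|n\cdot e^{Lp}|$ is nonzero, and tends to $0$ or to $\infty$ as $L\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\eta$ smaller than $|m|/2$ and than a third of every gap between distinct coordinates of $r$. In both sums the terms with $r_i>m$ vanish. The leading terms have a common sign, positive in (a), and exceed the remaining terms by a factor exponentially large in $L$. They tend to $0$ if $m<0$ and are unbounded if $m>0$.
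\end{proof}

\subsection{Tropical gradients}

Call $J\subseteq\{1,\dots,d\}$ a \emph{bottom set} of $q\in\R^d$ if $q_j=\min_iq_i$ for all $j\in J$. The empty set is allowed.

\begin{definition}\label{def:grad}
A map $\phi:\R^d\to\R^d$ with $\phi(0)=0$ is a \emph{tropical gradient} if:
\begin{enumerate}
\item[(G1)] $\phi(p)\in\Sigma(p)$ for $p\neq0$;
\item[(G2)] $\phi_i(p)=\phi_i(p\vee p_i)$ for all $p$ and $i$;
\item[(G3)] whenever $J$ is a bottom set of $q$ and $|J|\ge2$, the numbers $\phi_j(q+\tau\one_J)-\phi_j(q)$, $j\in J$, are all positive or all negative, for each sufficiently small $\tau\ne0$ for which $J$ is also a bottom set of $q+\tau\one_J$.
\end{enumerate}
\end{definition}

No continuity is required. Condition (G2) says that $\phi_i$ ignores the coordinates smaller than $p_i$. To motivate it, note that if $\phi(L^{-1}\log x)$ were a gradient in $x$, then $\partial_j\phi_i=(x_j/x_i)\,\partial_i\phi_j$, which is negligible when $p_j<p_i$. Condition (G3) deals with ties.

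The identity is a tropical gradient. More generally, let $c_i>0$ and let $g_i$ be strictly increasing with $g_i(0)=0$. Then
\begin{equation}\label{family}
\phi_i(p)=g_i(M)-c_i(M-p_i),\qquad M=\max_jp_j,
\end{equation}
is a tropical gradient. Indeed (G1) and (G2) are immediate. The differences in (G3) are $g_j(M+\tau)-g_j(M)$ if $J$ contains every index, and $c_j\tau$ otherwise.

\begin{lemma}\label{lem:plane}
Suppose that $n(p)\in\Sigma(p)$ is given for each $p\in\R^2\setminus\{0\}$ and depends only on the ray through $p$. Then there is a tropical gradient $\phi$ such that each $\phi(p)$, $p\neq0$, is a positive multiple of $n(p)$.
\end{lemma}

\begin{proof}
Put $\phi(0)=0$ and $\phi(t\one)=|t|\,n(t\one)$. Both coordinates increase strictly with $t$, which is (G3). If $p_1>p_2$, then $n_1(p)$ and $\phi_1(p_1\one)$ both have the sign of $p_1$, and both vanish if $p_1=0$. So we can scale $n(p)$ to make $\phi_1(p)=\phi_1(p_1\one)$. The case $p_2>p_1$ is symmetric. This gives (G2).
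\end{proof}

\subsection{$\phi$-endotactic differential inclusions}

We say that a vector $n$ \emph{supports $F$ in the direction $r\ne0$} if there are $\eta(r)>0$ and $L_0(r)$ such that
\begin{equation}\label{support}
\sup\{n\cdot w:\ w\in F(e^{Lp}),\ |p-r|<\eta(r)\}\le0\qquad\text{for every }L\ge L_0(r).
\end{equation}
The support is \emph{strict} if each of these suprema is negative. Both properties are unchanged when $n$ or $r$ is multiplied by a positive number.

\begin{definition}\label{def:incl}
Let $\phi$ be a tropical gradient. The inclusion $\dot x\in F(x)$ is \emph{$\phi$-endotactic} if $\phi(r)$ supports $F$ in the direction $r$ for every $r\neq0$. It is \emph{strictly $\phi$-endotactic} if, moreover, the support is strict whenever $\phi(r)\notin S^\perp$.
\end{definition}

\begin{remark}\label{rmk:BC}
A tropically endotactic inclusion of \cite{BC} prescribes a cone $K(N)$ on a fattened copy of each cone $N$ of a planar fan in logarithmic coordinates. It is required that $K(N')\subseteq K(N)$ when $N$ is a face of $N'$, and that $K(N)$ miss the interior of $B^\delta(N)$ for $N\ne\{0\}$.

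Let $r$ lie in the relative interior of $N$. A line separating $K(N)$ from $B^\delta(N)\supseteq B(r)$ has a normal in the closure of $\Sigma(r)$ that supports the inclusion in the direction $r$. This normal is in $\Sigma(r)$ unless the line is parallel to $\be_i$ for a leading index $i$. If such lines can be avoided, the inclusion is $\phi$-endotactic by Lemma~\ref{lem:plane}. A system $\dot x=f(x,t)$ whose velocities lie in the interiors of the cones, uniformly in $t$ and locally uniformly in $x$, is then strictly $\phi$-endotactic.
\end{remark}

\section{Persistence of $\phi$-endotactic differential inclusions}

The following is a precise form of Theorem~\ref{intro1}.

\begin{theorem}\label{thm:incl}
Let $\dot x\in F(x)$ be $\phi$-endotactic. There are $\theta>0$, $L_*>0$ and compact forward invariant regions $\cR_L$, $L\ge L_*$, such that
\begin{equation}\label{boxes}
\exp(\theta LQ)\subseteq\cR_L\subseteq\exp(LQ/2).
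\end{equation}
If the inclusion is strictly $\phi$-endotactic, then for each class $P$ there is $L_P\ge L_*$ such that every solution in $P$ enters $\cR_{L_P}$. The entry time is bounded on compact sets of initial conditions.
\end{theorem}

We will construct a piecewise affine Lyapunov function of $x$ whose slopes are finitely many of the vectors $\phi(r)$. The difficulty is that $\phi(r)$ may be used only close to the direction $r$, and we have no control over how close. We first prove two lemmas. The first builds the function and the second differentiates it.

Fix a tropical gradient $\phi$ and an arbitrary function $E:Q\to(0,\infty)$, the \emph{tolerance}. Let $V=(V_L)$ be a family of continuous functions on a set $D\subseteq Q$, defined for large $L$. We call it \emph{adapted} if there are finitely many pairs $(r,c)$, with $r\in Q$ and $c$ a real function of $L$, such that for all large $L$, each $p\in D$ satisfies
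\begin{equation}\label{adapted}
V_L(p)=\phi(r)\cdot e^{Lp}+c(L)\qquad\text{and}\qquad|p-r|<E(r)
\end{equation}
for at least one pair. The points $r$ are the \emph{tags}. This property is preserved by adding a function of $L$, by taking the maximum or minimum of two families, and by piecing finitely many families together continuously.

\begin{lemma}\label{lem:main}
For every tolerance there is an adapted family on $Q$.
\end{lemma}

\begin{proof}
For $q\in Q$, a bottom set $J$ of $q$, and $t=\min_iq_i$, put
\[
D(q,J,\eta)=\{p\in Q:\ |p_i-q_i|<\eta\text{ for }i\notin J,\quad p_j<t+\eta\text{ for }j\in J\}.
\]
By induction on $|J|$ we construct a number $\eta=\eta(q,J)>0$ and an adapted family $A^{q,J}$ on $D(q,J,\eta)$ such that:
\begin{enumerate}
\item[(i)] $A^{q,J}(p)=\phi(q)\cdot e^{Lp}+O(e^{L(t-\eta)})$ as $L\to\infty$, uniformly in $p$;
\item[(ii)] for $j\in J$ we have $\eta\le\eta(q,J\setminus\{j\})$, and $A^{q,J}(p)=A^{q,J\setminus\{j\}}(p)$ whenever $p_j>t-\eta$.
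\end{enumerate}
The case $q=\one$, $J=\{1,\dots,d\}$ is the lemma. For $J=\emptyset$, take $\eta=E(q)$ and $A^{q,\emptyset}=\phi(q)\cdot e^{Lp}$. Now let $J\neq\emptyset$, and put $\mu(p)=\max_{j\in J}p_j$.

\medskip\noindent\textbf{Construction on a layer.}
For $u\in[-1,t]$, let $q^u$ be obtained from $q$ by setting the coordinates in $J$ equal to $u$. Let $\eta_u=\min_{j\in J}\eta(q^u,J\setminus\{j\})$. The layer
\[
D_u=\{p\in Q:\ |p_i-q_i|<\eta_u\text{ for }i\notin J,\quad|\mu(p)-u|<\eta_u\}
\]
is the union of the relatively open sets $D(q^u,J\setminus\{j\},\eta_u)$, $j\in J$. Where the sets for $j\neq j'$ overlap, (ii) shows that $A^{q^u,J\setminus\{j\}}$ and $A^{q^u,J\setminus\{j'\}}$ both equal $A^{q^u,J\setminus\{j,j'\}}$. These families therefore define one adapted family $W^u$ on $D_u$. By (i),
\begin{equation}\label{layer}
W^u(p)=\phi(q^u)\cdot e^{Lp}+O(e^{L(u-\eta_u)}),
\end{equation}
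and the error is zero if $|J|=1$. For $i\notin J$ we have $q^u\vee q_i=q\vee q_i$, so (G2) gives
\begin{equation}\label{frozen}
\phi_i(q^u)=\phi_i(q)\qquad(i\notin J).
\end{equation}

\medskip\noindent\textbf{A finite chain of layers.}
Call $u>u'$ in $[-1,t]$ \emph{linked} if some $z\in(u',u)$ satisfies $u-\eta_u<z<u'+\eta_{u'}$ and, in case $|J|\ge2$, the coordinates in $J$ of $\phi(q^u)-\phi(q^{u'})$ are all positive or all negative. By (G3), each point is linked to all other points sufficiently near it. Consider the points that can be reached from $t$ by a finite decreasing chain of links. Their infimum can itself be reached, and must then equal $-1$. So there is a chain
\[
t=u_0>z_1>u_1>\dots>z_N>u_N=-1,
\]
where $z_k$ is the point given by the link between $u_{k-1}$ and $u_k$. Choose $\zeta>0$ so that
\[
[z_k-\zeta,z_k+\zeta]\subset(u_k,u_{k-1})\cap(u_{k-1}-\eta_{u_{k-1}},\,u_k+\eta_{u_k})\qquad(1\le k\le N).
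\]
Choose $0<\eta\le\min_k\eta_{u_k}$, with $t-\eta>z_1+\zeta$ if $N\ge1$. If $N=0$, take $A^{q,J}=W^t$.

\medskip\noindent\textbf{Joining the layers.}
By \eqref{frozen}, the vector $\Delta_k=\phi(q^{u_{k-1}})-\phi(q^{u_k})$ is supported on $J$. Let $\sigma_k\in\{-1,0,1\}$ be the common sign of its coordinates in $J$, and put
\[
W_k=W^{u_k}+\sum_{l=1}^k\sigma_le^{Lz_l}\qquad(0\le k\le N).
\]
If $\sigma_k=0$, then $|J|=1$ and $W_{k-1}=W_k$ where both are defined. Otherwise \eqref{layer} gives
\[
\sigma_k(W_{k-1}-W_k)=\sigma_k\Delta_k\cdot e^{Lp}-e^{Lz_k}+o(e^{Lz_k}).
\]
The first term on the right lies between two positive multiples of $e^{L\mu(p)}$. Hence, for large $L$, the left side is positive where $\mu=z_k+\zeta$ and negative where $\mu=z_k-\zeta$.

We now define $A^{q,J}$ on $D(q,J,\eta)$. On the slab $|\mu-z_k|\le\zeta$, it is $\max(W_{k-1},W_k)$ if $\sigma_k\ge0$ and $\min(W_{k-1},W_k)$ if $\sigma_k<0$. On the part of the complement of the slabs that contains the level $\mu=u_k$, it is $W_k$. By the choice of $\zeta$ and $\eta$, each $W_k$ is used only inside $D_{u_k}$. The signs just found show that the definitions agree on the boundaries of the slabs. Thus $A^{q,J}$ is continuous and adapted.

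If $p_j>t-\eta$ for some $j\in J$, then $\mu(p)>z_1+\zeta$, so $A^{q,J}(p)=W^t(p)=A^{q,J\setminus\{j\}}(p)$. This is (ii). Where $A^{q,J}=W_0$, property (i) follows from \eqref{layer}. Elsewhere $\mu(p)<t-\eta$, and $A^{q,J}=W_k$ with $k\ge1$. There (i) follows from \eqref{layer} and \eqref{frozen}, because $u_k$ and all the $z_l$ are less than $t-\eta$.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $V$ be adapted on $Q$, let $L$ be large, and let $x(t)=e^{Lp(t)}$ with $p(t)\in Q$ absolutely continuous. Then $V_L(p(t))$ is absolutely continuous. For almost every $t$, its derivative is $\phi(r)\cdot\dot x(t)$ for some tag $r$ with $|p(t)-r|<E(r)$.
\end{lemma}

\begin{proof}
The function $V_L$ is a continuous selection from finitely many smooth functions. Any convergent sequence has a subsequence on which the same function is selected, and this function agrees with $V_L$ at the limit. So the Dini derivatives of $V_L$ along segments are uniformly bounded, and $V_L$ is Lipschitz on $Q$. Two absolutely continuous functions have equal derivatives almost everywhere on the set where they agree. Apply this to $V_L(p(t))$ and each of the functions in \eqref{adapted}.
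\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:incl}]
\textbf{Invariant regions.}
Put $E(0)=1/2$. For $r\ne0$, choose $E(r)>0$ smaller than $|m(r)|/2$, than $\eta(r)$ in \eqref{support}, and than the number $\eta$ of Lemma~\ref{lem:out} for $n=\phi(r)$. Let $V$ be an adapted family on $Q$. Choose $L_*$ so large that, for $L\ge L_*$, property \eqref{adapted} holds, and \eqref{support} and Lemma~\ref{lem:out}(a) hold for all nonzero tags.

Let $\theta$ be half the least norm of a nonzero tag. If $r\ne0$ and $|p-r|<E(r)$, then $|p|>|r|/2$. So only the tag $0$ is used on $\theta Q$, and $V_L$ is constant there. Subtracting this constant, we may assume that $V_L=0$ on $\theta Q$.

Let $|p|=1$. By Lemma~\ref{lem:chain}, for almost every $\tau\in(0,1)$,
\[
\frac{d}{d\tau}V_L(\tau p)=\frac L\tau\sum_i\phi_i(r)\,\tau p_i\,e^{L\tau p_i}
\]
for a tag with $|\tau p-r|<E(r)$. This is zero if $r=0$, and positive otherwise by Lemma~\ref{lem:out}(a). The tag $0$ cannot occur for $\tau\ge1/2$. Hence $V_L\ge0$ on $Q$, and $V_L>0$ outside $Q/2$. The compact set
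\[
\cR_L=\{e^{Lp}:\ p\in Q,\ V_L(p)=0\}
\]
therefore satisfies \eqref{boxes}.

By Lemma~\ref{lem:chain} and \eqref{support}, $V_L$ does not increase along a solution while $p(t)=L^{-1}\log x(t)$ lies in $Q$. A solution starting in $\cR_L$ thus keeps $V_L=0$ and $|p(t)|\le1/2$. It never reaches $\partial Q$, so $\cR_L$ is forward invariant.

\medskip\noindent\textbf{Entry into a fixed region.}
Assume strictness and fix a class $P$. Apply Lemma~\ref{lem:main} again, changing only the value $E(0)$ to $\theta/2$, and call the resulting family $V'$. If $r\ne0$ is one of its tags and $\phi(r)\in S^\perp$, then $\phi(r)\cdot x$ is constant on $P$. By Lemma~\ref{lem:out}(b), for large $L$ no point $e^{Lp}\in P$ satisfies $|p-r|<E(r)$. Choose $L_P\ge L_*$ so that, for $L\ge L_P$, all such tags are excluded in this way, and \eqref{adapted} and \eqref{support} hold for $V'$ and its nonzero tags.

Let $L\ge2L_P$, and consider a solution in $\cR_L\cap P$. While $|p(t)|\ge\theta/2$, only tags with strict support can occur in Lemma~\ref{lem:chain}. There are finitely many, so $V'_L$ decreases at a rate at least $c_L>0$. Within a time depending only on $F$ and $L$, the solution must therefore reach $\exp(\theta LQ/2)\subseteq\cR_{L/2}$. Any compact subset of $P$ lies in $\cR_L$ for some $L=2^jL_P$. After $j$ such steps, all solutions starting in it are in $\cR_{L_P}$.
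\end{proof}

\begin{remark}\label{rmk:const}
The two sets of tags and $\theta$ depend only on $\phi$ and the function $\eta(\cdot)$. Each of $L_*$ and $L_P$ is the maximum of the numbers $L_0(r)$ over finitely many tags and of a constant depending only on $\phi$, $\eta(\cdot)$ and, for $L_P$, the class $P$.
\end{remark}

\section{Polynomial dynamical systems with variable coefficients}

\subsection{Definitions}

A \emph{Euclidean embedded graph} $G$ is given by finitely many edges $s_k\to s_k+v_k$, $k\in\cE\ne\emptyset$, with \emph{sources} $s_k$ and \emph{reaction vectors} $v_k$. We take $S=\operatorname{span}\{v_k\}$. Solutions of \eqref{vk} solve the inclusion with
\[
F_\eps(x)=\Big\{\sum_k\ka_kx^{s_k}v_k:\ \eps\le\ka_k\le1/\eps\Big\}.
\]
We call $G$ \emph{robustly permanent} (or \emph{robustly persistent}) if every system \eqref{vk} that it generates, for every $\eps$, is permanent (or persistent). An edge is a \emph{top edge} for $p$ if it maximizes $p\cdot s_k$.

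\begin{definition}\label{def:graph}
Let $\phi$ be a tropical gradient. The graph $G$ is \emph{$\phi$-endotactic} if, for every $p\ne0$ and every edge $k$ with $\phi(p)\cdot v_k>0$, there is an edge $l$ with
\[
\phi(p)\cdot v_l<0\qquad\text{and}\qquad p\cdot s_l>p\cdot s_k .
\]
\end{definition}

When $\phi$ is the identity, this is the definition of an \emph{endotactic} graph \cite{CNP,GMS}, in the form used in \cite{JPD}. Every weakly reversible graph is endotactic \cite{CNP}.

\subsection{Permanence of $\phi$-endotactic systems}

We can now prove Theorem~\ref{intro2}, together with a bound valid at all times.

\begin{theorem}\label{thm:graph}
Let $G$ be $\phi$-endotactic and $0<\eps\le1/2$. Every solution of \eqref{vk} extends to all $t\ge0$ and satisfies
\[
|\log x(t)|\le C_G\big(|\log x(0)|+\log(1/\eps)\big).
\]
Each class $P$ contains a compact forward invariant subset of $[\eps^{C},\eps^{-C}]^d$ that every solution in $P$ enters. The entry time is bounded uniformly over the choice of the $\ka_k$ and over compact sets of initial conditions. The constant $C_G$ depends only on $G$, and $C$ only on $G$ and $P$.
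\end{theorem}

\begin{proof}
Fix $r\ne0$. If $\phi(r)\in S^\perp$, then \eqref{support} is trivial. Otherwise some edge has $\phi(r)\cdot v_l<0$. Among these edges choose $l$ with $r\cdot s_l$ largest. By Definition~\ref{def:graph}, there are $\eta(r),g>0$, independent of $\eps$, such that $p\cdot(s_l-s_k)\ge g$ whenever $|p-r|<\eta(r)$ and $\phi(r)\cdot v_k>0$. Put $a=-\phi(r)\cdot v_l$ and $b=\sum_k|\phi(r)\cdot v_k|$. For $x=e^{Lp}$ with $|p-r|<\eta(r)$, and $w\in F_\eps(x)$,
\begin{equation}\label{flux}
\phi(r)\cdot w\le x^{s_l}\big(-a\eps+b\eps^{-1}e^{-gL}\big)\le-\tfrac12a\eps\,x^{s_l},
\end{equation}
provided that $L\ge L_0(r)=g^{-1}\log(2b/(a\eps^2))$. So $F_\eps$ is strictly $\phi$-endotactic.

By Remark~\ref{rmk:const}, $\theta$ does not depend on $\eps$, and $L_*$ and $L_P$ are $O(\log(1/\eps))$. For the first bound, apply Theorem~\ref{thm:incl} with $L=\max(L_*,|\log x(0)|/\theta)$. Solutions stay in compact sets, so they extend to all $t\ge0$. The absorbing set is $\cR_{L_P}\cap P$.
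\end{proof}

A power of $\eps$ is unavoidable, since $\dot x=\ka_1-\ka_2x$ can have the equilibria $\eps^{2}$ and $\eps^{-2}$.

\subsection{Necessary conditions}

For a matrix $A$, let $AG$ be the graph with sources $As_k$ and reaction vectors $Av_k$.

\begin{theorem}\label{thm:rot}
In any dimension, the following are equivalent:
\begin{enumerate}
\item[(a)] $G$ is endotactic;
\item[(b)] $AG$ is robustly permanent for every orthogonal $A$;
\item[(c)] $AG$ is robustly persistent for every orthogonal $A$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $G$ is endotactic, so is $AG$. Hence (a) implies (b) by Theorem~\ref{thm:graph}, and (b) clearly implies (c).

Suppose that $G$ is not endotactic. Call $(p,k)$ \emph{bad} if $p\cdot v_k>0$ and $p\cdot v_l\ge0$ for all $l$ in the set $\cE^+=\{l:\ p\cdot s_l>p\cdot s_k\}$. Choose a bad pair with $|\cE^+|$ minimal. Then $p\cdot v_l=0$ on $\cE^+$, since otherwise $(p,l)$ would be a bad pair with a smaller set. After an orthogonal map and a scaling of $p$, we may assume that $p=-\be_1$. Let $a_l$ be the first coordinate of $s_l$, so that $\cE^+=\{l:\ a_l<a_k\}$.

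For each $a\in\{a_l:\ l\in\cE^+\}$, put $\cE_a=\{l:\ a_l\le a\}$. We claim that there are $\lambda^a_l>0$ with
\begin{equation}\label{cancel}
\sum_{l\in\cE_a}\lambda_l^av_l=0 .
\end{equation}
If not, Stiemke's theorem of the alternative gives $u$ with $u\cdot v_l\ge0$ on $\cE_a$ and $u\cdot v_{k'}>0$ for some $k'\in\cE_a$. For small $\delta>0$, the pair $(p+\delta u,k')$ is then bad, and its set is contained in $\cE_a\setminus\{k'\}$. This contradicts minimality.

On the region $0<x_1\le1$, $|x_i-1|\le1/2$ $(i\ge2)$, choose $\ka_l$ as a function of $x$ so that
\[
\ka_lx^{s_l}=\sum_{a:\ l\in\cE_a}\lambda^a_lx_1^a\quad(l\in\cE^+),\qquad
\ka_kx^{s_k}=x_1^{a_k},\qquad
\ka_lx^{s_l}=\nu x_1^{a_l}\quad\text{otherwise},
\]
where $\nu>0$ is small. All the $\ka_l$ are bounded away from $0$ and $\infty$. By \eqref{cancel}, the edges of $\cE^+$ cancel, and $\dot x=x_1^{a_k}(v_k+O(\nu))$. The first coordinate of $v_k$ is negative, so $\dot x_1\le-cx_1^{a_k}$ and $|\dot x|\le C|\dot x_1|$ for some $c,C>0$. For small $\delta$, the solution starting at $(\delta,1,\dots,1)$ stays in the region, and $x_1\to0$ in finite or infinite time. Evaluating the $\ka_l$ along it gives a system \eqref{vk} that is not persistent.
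\end{proof}

We turn to fixed coordinates. Call $G$ \emph{stably permanent} if, for some $\delta>0$, it is robustly permanent and remains so after adding any finite set of edges $s_k\to s_k+v$ with $|v-v_k|\le\delta$. The strict analogue of the condition in \cite{BC} is
\begin{equation}\label{local}
\operatorname{conv}\{v_k:\ k\text{ is a top edge for }p\}\cap B(p)=\emptyset\qquad\text{for all }p\ne0 .
\end{equation}
By separation, \eqref{local} holds if and only if for each $p\neq0$ some $n\in\Sigma(p)$ has $n\cdot v_k<0$ for all top edges.

\begin{theorem}\label{thm:local}
In any dimension, a stably permanent graph satisfies \eqref{local}. For $d=2$, a graph is stably permanent if and only if it satisfies \eqref{local}. For each $d\ge3$, some graph satisfies \eqref{local} and is not robustly permanent.
\end{theorem}

The next lemma allows us to steer a solution along a prescribed curve. Write $h(x)=\max_lx^{s_l}$.

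\begin{lemma}\label{lem:steer}
Let $\cE'\subseteq\cE$ and $C\ge1$, and let $W$ be a compact subset of the interior of the cone generated by $\{v_k:\ k\in\cE'\}$. There is $\eps>0$ such that $h(x)w\in F_\eps(x)$ whenever $w\in W$ and $x^{s_k}\ge h(x)/C$ for all $k\in\cE'$. The coefficients can be chosen measurably in $(x,w)$.
\end{lemma}

\begin{proof}
For a fixed small $\nu>0$, the vector $w-\nu\sum_{l\in\cE}x^{s_l}v_l/h(x)$ lies in a bounded part of the cone. By Carath\'eodory's theorem it equals $\sum_{k\in\cE'}\lambda_kv_k$, with $\lambda_k\ge0$ bounded and measurable. Take $\ka_k=\nu+\lambda_kh(x)/x^{s_k}$ for $k\in\cE'$, and $\ka_l=\nu$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Suppose that \eqref{local} fails for $p$, and let $w$ lie in the intersection. For each top edge $k$, add the edges with source $s_k$ and reaction vectors $v_k\pm\delta\be_i$, $1\le i\le d$. Now $w$ is interior to the cone generated by the top reaction vectors. Moving $w$ slightly within $B(p)$, we may assume that $w_i\ne0$ for all leading $i$. With $m=m(p)$ and $\tau$ large, put
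\[
y_i(\tau)=|w_i|e^{m\tau}\ \ (p_i=m),\qquad y_i(\tau)=1-w_ie^{m\tau}\ \ (p_i>m),\qquad y_i(\tau)=e^{p_i\tau}\ \ (p_i<m).
\]
Then $\log y(\tau)=\tau p+O(1)$ and $y'(\tau)=|m|e^{m\tau}(w+o(1))$. So Lemma~\ref{lem:steer} applies along $y$, with $\cE'$ the set of top edges. After a change of time, $y$ solves a system generated by the enlarged graph, and it leaves every compact subset of $\R^d_{>0}$. Thus $G$ is not stably permanent.

Now let $d=2$ and assume \eqref{local}. The pair consisting of $\Sigma(p)$ and the set of top edges takes finitely many values, so finitely many normals $n(p)$ suffice. For small $\delta$, they also have negative products with the top reaction vectors of every enlarged graph. By Lemma~\ref{lem:plane}, every such graph is $\phi$-endotactic, and Theorem~\ref{thm:graph} applies.

The example for $d\ge3$ is given in Section~\ref{sec:three}.
\end{proof}

\section{Example systems}

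\subsection{A modified Lotka--Volterra system with many predators}

For $\alpha>0$, $0<\beta<1$ and $N\ge1$, consider
\begin{equation}\label{LV}
\dot x_0=\ka_0x_0-\sum_{i=1}^N\ka_ix_0x_i+\beta\sum_{i=1}^N\ka_i'x_i,\qquad
\dot x_i=\alpha\ka_0x_0+\ka_ix_0x_i-\ka_i'x_i\quad(1\le i\le N),
\end{equation}
with variable coefficients. The case $N=1$ is the first example of \cite{BC}. The graph has a growth edge with monomial $x_0$, predation edges with monomials $x_0x_i$, and death edges with monomials $x_i$. It is not endotactic, as the direction $\be_0$ shows.

Choose $0<\gamma'<\beta<\gamma<1-\delta<1$ and $c>\gamma+1/\alpha$. Let $g(M)=\gamma M$ for $M\ge0$ and $g(M)=\gamma'M$ for $M\le0$. In \eqref{family}, take
\[
\phi_0=M-\delta(M-p_0),\qquad\phi_i=g(M)-c(M-p_i).
\]
The products of $\phi$ with the three kinds of reaction vector are $\phi_0+\alpha\sum_{i\ge1}\phi_i$, $\phi_i-\phi_0$ and $\beta\phi_0-\phi_i$. It suffices to show that, among the top edges, no product is positive and at least one is negative.
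\begin{itemize}
\item If $p_0>0$, no death edge is a top edge, and $\phi_i\le\gamma M<(1-\delta)M\le\phi_0$. Growth is a top edge only if $p_i\le0$ for all $i\geq1$. Its product is then at most $M(1+\alpha(\gamma-c))<0$.
\item If $p_0<0$, no predation edge is a top edge. A top death edge has $p_i=M$, and its product $\beta(1-\delta)M+\beta\delta p_0-g(M)$ is negative because $p_0<0$ and $p_0\le M$. Growth is a top edge only if $M=p_0$, and then all coordinates of $\phi$ are negative.
\item If $p_0=0<M$, the top edges are the predation and death edges with $p_i=M$. Their products are $(\gamma-1+\delta)M<0$ and $(\beta(1-\delta)-\gamma)M<0$.
\item If $p_0=0=M$, growth is a top edge, with product $\alpha c\sum_{i\ge1}p_i<0$. All other top edges have product zero.
\end{itemize}
By Theorem~\ref{thm:graph}, the system \eqref{LV} is permanent for every $N$.

\subsection{A planar spiral}\label{sec:spiral}

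We show that the boundary case in Remark~\ref{rmk:BC} must be excluded. Consider
\begin{equation}\label{spiral}
\dot x=x^6y^{18}+x^{-12}-x^{-6}y^{-18},\qquad\dot y=x^{-18}y^6+y^{-12}-x^{18}y^{-6}.
\end{equation}
Multiplication by $(xy)^{19}$ turns this into a mass action system with the same orbits. Number the terms in the order written. Their reaction vectors are $\be_1,\be_1,-\be_1,\be_2,\be_2,-\be_2$, and their sources are $6\sigma_k$, where
\[
\sigma_1,\dots,\sigma_6=(1,3),\ (-2,0),\ (-1,-3),\ (-3,1),\ (0,-2),\ (3,-1).
\]
Each row below lists a sector, a vector $n$, a term $k$, and all the terms $l$ for which $n\cdot v_l$ has the sign opposite to $n\cdot v_k$. In every row, $(\sigma_k-\sigma_l)\cdot p\ge1$ at both generators $p$ of the sector.
\[
\begin{array}{c|c|c|c|c}
\text{row}&\text{generators}&n&k&l\\\hline
1&(-4,-1),\ (-1,3)&(-1,0)&2&3\\
2&(-1,3),\ (1,2)&(-1,1)&1&3,4,5\\
3&(1,2),\ (3,1)&(0,1)&6&4,5\\
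4&(3,1),\ (1,-2)&(1,1)&6&1,2,4,5\\
5&(1,-2),\ (1,-4)&(1,1)&3&1,2,4,5\\
6&(1,-4),\ (-4,-1)&(0,-1)&5&6\\\hline
7&(-2,3),\ (3,2)&(1,5)&1&3,6\\
8&(3,2),\ (2,-3)&(5,-1)&6&3,4,5\\
9&(2,-3),\ (-3,-2)&(-1,-5)&3&1,2,4,5\\
10&(-3,-2),\ (-2,3)&(-5,1)&4&1,2,6
\end{array}
\]

\medskip\noindent\textbf{The system is tropically endotactic in the sense of \cite{BC}.}
Sectors 1--6 cover the plane and have $n\cdot v_k<0$. So $n\cdot(\dot x,\dot y)<0$ whenever $(\log x,\log y)$ is far from the origin and lies in a slightly enlarged copy of the sector. The escape cones $B^\delta$ displayed in \cite[Section 2.3]{BC} lie in $\{w_1\le0\}$ on sector 1, in $\{w_2\ge0\}$ on sector 3, and in $\{w_2\le0\}$ on sector 6. They are thin cones near $\be_2$ on sector 2, and near $\be_1$ on sectors 4 and 5. In each case they lie in $\{n\cdot w\ge0\}$.

Take a fine fan that subdivides each of the six sectors. Assign to each ray the half-plane $\{n\cdot w\le0\}$ of a sector containing it. Assign to each two-dimensional cone the intersection of the half-planes of its two rays, and to the origin the whole plane. The face condition holds by construction. Each two-dimensional cone has a ray interior to its sector, so every assigned cone other than the last misses the interior of its escape cone. With sufficient fattening, the vector field \eqref{spiral} lies everywhere in the interiors of the assigned cones.

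\medskip\noindent\textbf{The system is not permanent.}
Put $Z=(X,Y)=(\log x,\log y)$ and $\Lambda=\max(|X+5Y|,|5X-Y|)$. On sectors 7--10 we have $\Lambda=n\cdot Z$ and $n\cdot v_k>0$. Term $j$ contributes $\pm\exp(6\sigma_j\cdot Z-X)$ to $\dot X$, or $\pm\exp(6\sigma_j\cdot Z-Y)$ to $\dot Y$. At the generators $|X-Y|\le5$, so the exponent of term $k$ exceeds that of each term $l$ by at least $6-5=1$. By linearity the excess is at least a positive multiple of $|Z|$ on the whole sector. Hence, once $\Lambda$ is large, it increases at a rate that is bounded away from zero on compact sets. Every solution starting with $\Lambda$ large leaves all compact subsets of $\R^2_{>0}$.

The step of the proof in \cite{BC} that fails here is the joining of the four polygonal pieces into a closed curve.

\subsection{Failure of the local condition for $d\ge3$}\label{sec:three}

Let $\Gamma$ be the set of Euclidean unit vectors proportional to $(1,a,b,0,\dots,0)$, where $(a,b)$ is on the boundary of $[0.6,0.8]\times[0.2,0.4]$. To the sides $b=0.2$, $a=0.8$, $b=0.4$, $a=0.6$ assign, in this order, the vectors
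\[
w=\be_1+\be_2,\qquad\be_1+\be_3,\qquad\be_1-\be_2,\qquad\be_1-\be_3 .
\]
The set $\Gamma$ lies in $U=\{p:\ p_1>\max(0,p_2,\dots,p_d)\}$, where $\Sigma(p)=\{n:\ n_1>0\}$. By interpolation there is a continuous field $n(p)\in\Sigma(p)$ on the unit sphere that equals $p$ outside $U$ and equals
\[
(1,\ 20(b-0.3),\ -20(a-0.7),\ 0,\dots,0)
\]
on $\Gamma$. On each side, $n\cdot w=-1$.

Take as sources a finite $(\delta/2)$-dense subset of the sphere, using Euclidean distance. Give each source $s$ the reaction vector $-n(s)$. If $s$ is within $\delta$ of a side with vector $w$, also give it the $2d$ vectors $w\pm\delta\be_i$. The top sources for a unit vector $p$ are those nearest to $p$. For small $\delta$, uniform continuity gives $n(p)\cdot v_k<0$ for all top edges. So \eqref{local} holds.

Start at $(x_1,x_1^{0.6},x_1^{0.2},1,\dots,1)$ with $x_1$ large. Move along the four vectors $w$ in turn, until $x_2=x_1^{0.8}$, $x_3=x_1^{0.4}$, $x_2=x_1^{0.6}$ and $x_3=x_1^{0.2}$ respectively, and repeat. Each leg changes $x_1$ by $O(x_1^{0.8})$, so the direction of $\log x$ stays within $\delta/2$ of the corresponding side. A largest monomial therefore always belongs to a source carrying the vectors $w\pm\delta\be_i$. Lemma~\ref{lem:steer}, applied to finitely many sets $\cE'$, shows that this path is a solution of a system \eqref{vk} after a change of time. Each circuit increases $x_1$ by at least $1$, so the solution is unbounded.

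This completes the proof of Theorem~\ref{thm:local}. It also shows that (G1) alone would not suffice in Theorem~\ref{thm:graph}.

\subsection{Toric differential inclusions}

Given a complete polyhedral fan and $\delta>0$, the toric differential inclusion of \cite{Cr} takes $F(x)$ to be the cone generated by the polars of those cones of the fan that are within distance $\delta$ of $\log x$. Fix $r\ne0$. If $p$ is near $r$ and $L$ is large, every cone within distance $\delta$ of $Lp$ contains $r$. Hence $r\cdot w\le0$ for all $w\in F(e^{Lp})$, and the inclusion is $\phi$-endotactic with $\phi$ the identity. By Theorem~\ref{thm:incl}, every solution of a toric differential inclusion is bounded and persistent. This removes the boundedness hypothesis from the persistence theorem of \cite{Cr}.

\section{Future Work}

We have not found a necessary and sufficient condition for stable permanence in fixed coordinates when $d\ge3$. Section~\ref{sec:three} shows that such a condition must take account of cycles of directions. Tropical gradients rule out the harmful cycles, but we do not know the weakest condition that does so. In the plane, it remains to classify the boundary case of Remark~\ref{rmk:BC}, where Section~\ref{sec:spiral} suggests that the answer depends on the slopes of the rays of the fan.

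\end{document}
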